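\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\va}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
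\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[Stability of line-tied steady states]{Stability of line-tied steady states of the non-resistive MHD equations with non-uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a viscous, compressible, perfectly conducting fluid between two plates, near a three-dimensional steady state whose field lines join the plates. The steady state need not be symmetric or close to a constant. We prove that the energy principle decides its nonlinear stability, apart from the marginal case. In the stable case every small perturbation, including one that changes the braiding of the field lines, relaxes to a smooth steady state faster than any power of time, and the current stays bounded. We also show that every small smooth braid is realized by a smooth force-free field. This answers Parker's problem in a neighborhood of each stable state.
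\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A viscous plasma of infinite conductivity, confined between two rigid plates, obeys the compressible non-resistive magnetohydrodynamic (MHD) equations:
\begin{align}\label{MHD}
\begin{cases}
\pa_t\rho+\diver(\rho u)=0,\\
\rho(\pa_tu+u\cdot\na u)+\na P(\rho)-\mu\Delta u-(\mu+\mu')\na\diver u=\curl B\times B,\\
\pa_tB=\curl(u\times B),\qquad \diver B=0,\\
u|_{\pa\Omega}=0,\qquad (\rho,u,B)|_{t=0}=(\rho_0,u_0,B_0).
\end{cases}
\end{align}
The unknowns are the density $\rho$, the velocity $u$ and the magnetic field $B$ in the layer $\Omega=\T^2\times(0,1)$. We take $P$ smooth with $P'>0$ on $(0,\infty)$, and constant viscosities with $\mu>0$ and $2\mu+3\mu'\ge0$. The field lines move with the fluid, so their ends on the plates stay fixed. One says that they are \emph{line-tied}.

The smooth steady states $(\rho_s,0,B_s)$, $\rho_s>0$, are the solutions of
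\begin{align}\label{state}
\curl B_s\times B_s=\na P(\rho_s),\qquad \diver B_s=0.
\end{align}
The energy principle of Bernstein, Frieman, Kruskal and Kulsrud \cite{BFKK} determines their linear stability from the quadratic form
\begin{align}\label{dW}
\de W(\zeta)=\int_\Omega\Big(|Q|^2-\curl B_s\cdot(Q\times\zeta)+P'(\rho_s)\diver(\rho_s\zeta)\diver\zeta\Big)dx,\quad Q=\curl(\zeta\times B_s),
\end{align}
that is, from the sign of
\begin{align*}
\sigma=\inf\big\{\de W(\zeta):\ \zeta\in H^1_0(\Omega),\ \norm{\zeta}_{L^2}=1\big\}.
\end{align*}

Since $\rho$ and $B$ do not diffuse, nonlinear stability is delicate even for a uniform field. For that case in the whole space we refer to \cite{LXZ,AZ} for incompressible fluids and to \cite{WW} for two-dimensional compressible fluids. In a layer, Tan and Wang \cite{TW} proved global existence and almost exponential decay near a uniform transversal field, by the two-tier energy method of Guo and Tice \cite{GT2}. Nonlinear stability and instability criteria for fluids stratified by gravity were found by Wang \cite{W} and by Jiang and Jiang \cite{JJ}. In these works the steady field is constant or depends on one coordinate, and its lines are straight. As far as we know, it has remained open whether $\sigma>0$ implies nonlinear stability, or even global existence, for a general three-dimensional solution of \eqref{state}.

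There is a second question behind this one. A general perturbation changes the way in which the field lines connect the plates. The solution then cannot return to $(\rho_s,0,B_s)$, and it is not clear that there is any smooth steady state for it to approach. Parker \cite{P} argued, by perturbing a uniform field, that for almost all braidings there is none, so that relaxation must create current sheets. Deciding this is known as Parker's problem. It is often posed for force-free fields, $\curl B\times B=0$; see the survey \cite{PH}, and \cite{M} for magnetic relaxation in general. Formal expansions and linear analyses \cite{vB,ZL,CS} indicate that small braids do have smooth equilibria. In the reduced model of \cite{vB} the question becomes a two-point problem for the planar Euler equations, to which the local theory of \cite{EM} applies. Bineau \cite{B} constructed force-free fields near potential fields, but he prescribed the current on the boundary and not the connection of the field lines. For toroidal domains, where the lines are not tied, obstructions to relaxation are proved in \cite{EP}.

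In this paper we answer the first question for line-tied fields, and the second one near every stable state. We call a smooth divergence-free field $B$ \emph{crossing} if $B_3>0$ on $\pa\Omega$ and every point of $\bar\Omega$ lies on an integral curve that runs from the lower plate to the upper plate in finite time. This holds, for example, if $B_3>0$ in $\bar\Omega$. We call $(\rho',B')$ a \emph{frozen-in image} of $(\rho,B)$ if
\begin{align*}
\rho'\circ\chi=\frac{\rho}{\det\na\chi},\qquad B'\circ\chi=\frac{\na\chi\,B}{\det\na\chi}
\end{align*}
for a smooth diffeomorphism $\chi$ of $\bar\Omega$ that is isotopic to the identity through maps fixing $\pa\Omega$ pointwise.

\smallskip
\noindent\textbf{Notations.}
We write $y=(y_h,y_3)$ with $y_h\in\T^2$. The symbols $\pa_h$, $\pa^\beta$, $\pa^\gamma$ always denote horizontal derivatives, and $(\na Y)_{il}=\pa_lY_i$. We set
\begin{align*}
\norm{f}_k=\norm{f}_{L^2(0,1;H^k(\T^2))},\qquad \norm{f}=\norm{f}_0,\qquad \norm{f}_{j,k}=\sum_{i\le j}\norm{\na^if}_k,
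\end{align*}
and $H^{j,k}$ is the space with the last norm. We abbreviate $L^p(0,1;L^q(\T^2))$ to $L^p_3L^q_h$. Integrals without a domain are over $\Omega$, and smooth means $C^\infty$ up to the boundary. The letters $c,C$ denote positive constants independent of time, and $X\ls Y$ means $X\le CY$.

\smallskip
We begin with the stable case.

\begin{theorem}\label{stable}
Let $(\rho_s,B_s)$ be a smooth solution of \eqref{state} with $B_s$ crossing and $\sigma>0$. Let $(\rho_0,u_0,B_0)$ be smooth, with $\diver B_0=0$ and $u_0|_{\pa\Omega}=0$. If
$$\va=\norm{(\rho_0-\rho_s,u_0,B_0-B_s)}_{C^{16}}$$
is small enough, then \eqref{MHD} has a unique global strong solution, and
\begin{align}\label{bound}
\sup_{t\ge0}\Big(\norm{(\rho-\rho_s,B-B_s)(t)}_{W^{1,\infty}}+\norm{u(t)}_{H^1\cap L^\infty}\Big)\le C\va.
\end{align}
Moreover, there is a smooth solution $(\rho_\infty,B_\infty)$ of \eqref{state}, which is a frozen-in image of $(\rho_0,B_0)$ and does not depend on $u_0$, such that for every $r>0$,
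\begin{align}\label{decay}
\norm{(\rho-\rho_\infty,B-B_\infty)(t)}_{W^{1,\infty}}+\norm{u(t)}_{H^1\cap L^\infty}\le C_r(1+t)^{-r}.
\end{align}
The constant $C_r$ depends on higher norms of the data. The state $(\rho_\infty,B_\infty)$ again satisfies $\sigma>0$.
\end{theorem}

By a strong solution we mean that, on bounded time intervals, $(\rho,1/\rho,B)\in L^\infty_tW^{1,\infty}$, $u\in C_tH^1_0\cap L^2_t(H^2\cap W^{1,\infty})$ and $\pa_tu\in L^2_tH^1$.

\begin{Remark}
There are stable states far from any constant. One may take $\rho_s$ constant and $B_s=\na\phi$, where $\phi$ is harmonic and $\pa_3\phi$ has arbitrary smooth positive boundary values with equal flux through the two plates. Then $\de W$ controls $Q$ and $\diver\zeta$, and integrating $B_s\cdot\na\zeta-\zeta\cdot\na B_s=Q+B_s\diver\zeta$ along the field lines gives $\sigma>0$. One may also take any positive $\rho_s(x_h)$ and $B_s=b(x_h)e_3$ with $b>0$ and $P(\rho_s)+b^2/2$ constant. These states carry arbitrarily large currents, and $\sigma>0$ by \eqref{garding} below.
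\end{Remark}

The next theorem shows that the sign condition is the right one.

\begin{theorem}\label{unstable}
Let $(\rho_s,B_s)$ be a smooth solution of \eqref{state} with $B_s$ crossing and $\sigma<0$. There are $\la,\vartheta,c>0$ with the following property. For each small $\iota>0$ there are smooth data, within $O(\iota)$ of $(\rho_s,0,B_s)$ in every $C^k$ and with $(\rho_0,B_0)$ a frozen-in image of $(\rho_s,B_s)$, whose strong solution exists up to $T_\iota=\la^{-1}\log(\vartheta/\iota)$ and satisfies $\norm{u(T_\iota)}_{L^2}\ge c$.
\end{theorem}

Our last result concerns the force-free form of Parker's problem. Let $\de W_0$ be \eqref{dW} without the pressure term.

\begin{theorem}\label{forcefree}
Let $B_s$ be a smooth, divergence-free, force-free field with $B_{s,3}>0$ in $\bar\Omega$. Assume that $\de W_0(\zeta)\ge c\norm{\zeta}^2$ for all $\zeta\in H^1_0$ with $\zeta_3=0$. Then every smooth divergence-free $B_0$ with $\norm{B_0-B_s}_{C^{16}}$ small enough has a smooth force-free frozen-in image.

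In particular, for every smooth diffeomorphism $f$ of $\T^2$ close enough to the identity in $C^{17}$, there is a smooth force-free field with $B_3=1$ on the lower plate whose line issuing from $(x_h,0)$ ends at $(f(x_h),1)$.
\end{theorem}

\begin{Remark}
Thus the braids that admit a smooth equilibrium contain a full neighborhood of each stable state, and in this sense Parker's assertion about almost all braidings fails. Our results are local. They do not decide whether current sheets form for braids far from every stable state. We also do not treat $\sigma=0$, fields with null points, or incompressible fluids.
\end{Remark}

Our starting point is the method by which Tan, Wang and Wang \cite{TWW} handled a large doping profile in the Navier--Stokes--Poisson equations. Their basic energy estimate, weighted by the steady state, contains no commutator. At higher order the commutators have large coefficients but are of lower order, so interpolation reduces them to quantities that the basic estimate already controls. A cross term supplies the dissipation of the non-diffusive unknown.

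Two obstacles arise for \eqref{MHD}. First, the final state is unknown. We therefore apply the basic estimate to the equation differentiated in time, and we obtain the steady state only at the end, as a limit. Second, the restoring force controls only the divergence of the displacement $\xi$ and its derivative along the field. Across the field it gains no derivative, so the commutators are as strong as the dissipation and interpolation cannot absorb them. We restore the mechanism of \cite{TWW} in two steps. We pull the force back to field-line coordinates before differentiating it, and we replace $\pa^\beta\xi$ by a corrected derivative, in the spirit of Alinhac's good unknown \cite{A}. The same quadratic form then governs every order, with errors that can be absorbed (Lemma \ref{key}). As a result the energy of order $N$ grows at most like $t^3$, whatever $N$ is, and a two-tier argument as in \cite{GT2,TW} gives rapid decay.

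Section \ref{s2} introduces the coordinates and studies the energy near the steady state. Theorems \ref{stable}, \ref{unstable} and \ref{forcefree} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5}. The calculus inequalities and the local existence theory are in the Appendix.

\section{Steady state}\label{s2}

\subsection{Field-line coordinates}

Let $B_0$ be crossing, let $\Phi_\tau$ be its flow, and let $\tau(y_h)$ be the time that the line from $(y_h,0)$ needs to reach the upper plate. Put
\begin{align*}
\eta_0(y)=\Phi_{y_3\tau(y_h)}(y_h,0),\qquad b(y_h)=B_{0,3}(y_h,0),\qquad m=\rho_0(\eta_0)\det\na\eta_0.
\end{align*}
By transversality $\eta_0$ is a smooth diffeomorphism of $\bar\Omega$. Liouville's formula gives $\det\na\eta_0=\tau b$, and so $B_0\circ\eta_0=b\,\pa_3\eta_0/\det\na\eta_0$. The same construction for the steady state gives $\eta_s,b_s,m_s$. By the smooth dependence of flows on the vector field, a divergence-free $B_0$ close to $B_s$ is crossing, and
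\begin{align}\label{labels}
\norm{(\eta_0-\eta_s,b-b_s,m-m_s)}_{C^{15}}\ls\norm{(\rho_0-\rho_s,B_0-B_s)}_{C^{16}}.
\end{align}

Let $\eta$ solve $\pa_t\eta=u(t,\eta)$ with $\eta(0)=\eta_0$, and set
\begin{align*}
v=\pa_t\eta,\qquad J=\det\na\eta,\qquad a=J(\na\eta)^{-T},\qquad U=(\pa_3\eta,J).
\end{align*}
Piola's identity says that $a:\na Y=\diver(a^TY)$ for every $Y$. The equations for $\rho$ and $B$ are solved by
\begin{align}\label{frozen}
\rho\circ\eta=m/J,\qquad B\circ\eta=b\,\pa_3\eta/J.
\end{align}
As in Newcomb's Lagrangian formulation \cite{N}, the potential energy is $\int W(y,U)$, where
\begin{align}\label{W}
W(y,p,J)=\frac{b^2|p|^2}{2J}-\int_1^JP(m/z)\,dz.
\end{align}
The Hessian of $W$ in $(p,J)$ is positive definite, since its value on $(q,\theta)$ is $b^2J^{-1}|q-\theta p/J|^2+mJ^{-2}P'(m/J)\theta^2$. Define
\begin{align*}
\Sigma=W_p\otimes e_3+W_Ja,\qquad F=\diver\Sigma=\pa_3(W_p)+a\na(W_J),\qquad \bA=\frac{\pa\Sigma}{\pa(\na\eta)}.
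\end{align*}
Here $W$ and its partial derivatives are evaluated at $(y,U)$. The tensor $\bA$ is the Hessian of $W(y,U)$ with respect to $\na\eta$, so it is symmetric. Since $W_p=bB\circ\eta$ and $W_J=-(P+|B|^2/2)\circ\eta$, we have
\begin{align}\label{force}
F=J\,(\curl B\times B-\na P)\circ\eta.
\end{align}
Hence \eqref{MHD} becomes
\begin{align}\label{Lag}
\begin{cases}
m\,\pa_tv-\diver(\bM\na v)=F,\qquad \pa_t\eta=v,\\
v|_{\pa\Omega}=0,\qquad(\eta,v)|_{t=0}=(\eta_0,v_0).
\end{cases}
\end{align}
The symmetric positive definite tensor $\bM=\bM(\na\eta)$ is given by
$$\bM G:G=\mu J|G(\na\eta)^{-1}|^2+(\mu+\mu')J^{-1}(a:G)^2.$$
On $H^1_0$ we use the forms
\begin{align*}
\cH_\eta(Y,\varphi)=\int\bA\na Y:\na\varphi,\qquad \cM_\eta(Y,\varphi)=\int\bM\na Y:\na\varphi,
\end{align*}
and we write $\cH_s,\cM_s$ for those of the steady state. A variation $Y=\zeta\circ\eta_s$ changes $\rho$ by $-\diver(\rho_s\zeta)$ and $B$ by $Q$, to first order. Linearizing \eqref{force} at the steady state, where $F=0$, we find
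\begin{align}\label{HdW}
\cH_s(Y,Y)=\de W(\zeta).
\end{align}

We shall not use the formula \eqref{W} in the estimates, and this freedom is needed in Section \ref{s5}. From now on we assume only the following:
\begin{itemize}
\item $\eta_s$ is a smooth orientation-preserving diffeomorphism of $\bar\Omega$, and $m_s>0$ is smooth;
\item $W_s(y,U)$ is smooth for $J>0$, with positive definite Hessian in $U$, and the force $F$ of the pair $(W_s,\eta_s)$ vanishes;
\item $W,m,\eta_0,v_0$ are smooth, and $v_0|_{\pa\Omega}=0$.
\end{itemize}
We fix a compact neighborhood $\mathcal K$ of the graph of $U_s$, and measure the perturbation by
\begin{align*}
\va_N=\norm{(\eta_0-\eta_s,v_0,m-m_s)}_{C^{N+3}}+\norm{W-W_s}_{C^{N+3}(\mathcal K)}.
\end{align*}
We say that the steady state is \emph{stable} if $\cH_s(Y,Y)\ge c\norm{Y}^2$ on $H^1_0$.

\subsection{The energy near the steady state}

In this subsection we assume that, for a small $\de>0$,
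\begin{align}\label{near}
\norm{\eta-\eta_s}_{2,4}\le\de,\qquad \va_{12}\le\de.
\end{align}
By Lemma \ref{A1}, $\na\eta$ and its first two horizontal derivatives are bounded. For fields in $H^1_0$ we set
\begin{align*}
|Y|_\eta=\norm{\pa_3Y}+\norm{a:\na Y},\qquad |\psi|_*=\norm{\pa_3\psi}+\norm{\diver\psi}.
\end{align*}
Since $a:\na(\na\eta\,\psi)=\diver(J\psi)$, Lemma \ref{A1} shows that $\psi\mapsto\na\eta\,\psi$ is an isomorphism of $H^1_0$, and that
\begin{align}\label{equiv}
|\psi|_*\ls|\na\eta\,\psi|_\eta\ls|\psi|_*.
\end{align}
These norms do not control horizontal derivatives. The following lemma compensates for this.

\begin{lemma}\label{null}
For $Y,\psi\in H^1_0$ and a vector field $g$,
\begin{align}
\Big|\int g\cdot(\na Y\,\psi)\Big|&\ls\norm{g}_3\norm{\pa_3Y}\,|\psi|_*,\label{null1}\\
\Big|\int g\cdot(\na Y\,\pa_3\psi)\Big|&\ls\norm{g}_{1,3}\norm{\pa_3Y}\,|\psi|_*.\label{null2}
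\end{align}
\end{lemma}
\begin{proof}
We may take $Y,\psi\in C_c^\infty$. After a horizontal integration by parts, the first integral equals
\begin{align*}
\int\psi_3\,g\cdot\pa_3Y-\int Y\cdot\big((\psi_h\cdot\na_h)g+(\diver\psi-\pa_3\psi_3)g\big).
\end{align*}
We bound $g$ and $\pa_hg$ in $L^2_3L^\infty_h$, and the undifferentiated factors $Y,\psi$ in $L^\infty_3L^2_h$ by \eqref{poin}. This gives \eqref{null1}. Two integrations by parts show that the second integral equals
\begin{align*}
\int g\cdot\pa_3Y\diver\psi+\int(\na g\,\psi)\cdot\pa_3Y-\int\pa_3g\cdot(\na Y\,\psi).
\end{align*}
For the first two terms we use $g\in L^\infty$ and $\na g\in L^2_3L^\infty_h$. The last one is covered by \eqref{null1}.
\end{proof}

The pull-back of the force has components $\pa_l\eta\cdot F=\pa_l\eta\cdot\pa_3(W_p)+J\pa_l(W_J)$. By the chain rule,
\begin{align}\label{pull}
(\na\eta)^TF=\pa_3\big((\na\eta)^TW_p\big)+\na(JW_J-W)+W_y.
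\end{align}
This is the energy-momentum identity of the calculus of variations. Its advantage here is that a test field $\psi$ enters only through $\psi$, $\pa_3\psi$ and $\diver\psi$, and these operations commute with $\pa^\beta$. For $Y,\psi\in H^1_0$ and $V\in L^2(\Omega;\mathbb R^4)$, define
\begin{align*}
\cB_\eta(Y,V;\psi)&=\int W_p\cdot(\na Y\,\pa_3\psi)+\int D_UW_p[V]\cdot(\na\eta\,\pa_3\psi)\\
&\quad+\int D_U(JW_J-W)[V]\diver\psi-\int D_UW_y[V]\cdot\psi.
\end{align*}
By \eqref{null2} and \eqref{near},
\begin{align}\label{Bbound}
|\cB_\eta(Y,V;\psi)|+\de^{-1}|(\cB_\eta-\cB_s)(Y,V;\psi)|\ls(\norm{\pa_3Y}+\norm{V})\,|\psi|_*.
\end{align}
We test \eqref{pull} with $-\psi$ and differentiate with respect to $\eta$ in a direction $Y\in C_c^\infty$. This yields
\begin{align}\label{HB}
\cH_\eta(Y,\na\eta\,\psi)=\cB_\eta\big(Y,(\pa_3Y,a:\na Y);\psi\big)+\int F\cdot(\na Y\,\psi),
\end{align}
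and the identity extends to $Y\in H^1_0$ by density.

We can now show that positivity persists at nearby configurations, whether or not they are steady.

\begin{Proposition}\label{coercive}
There are $\de,c>0$ and $\Lambda\ge0$ such that \eqref{near} implies
\begin{align}\label{coer}
\cH_\eta(Y,Y)+\Lambda\norm{Y}^2\ge c\,|Y|_\eta^2\qquad\text{for all }Y\in H^1_0.
\end{align}
If the steady state is stable, one can take $\Lambda=0$.
\end{Proposition}
\begin{proof}
Consider first the steady state. Put $\zeta=Y\circ\eta_s^{-1}$, $V=(\pa_3Y,a_s:\na Y)$ and $\pi=W_{s,J}\circ\eta_s^{-1}$. Expanding the determinant to second order and integrating by parts, we get
\begin{align}\label{garding}
\cH_s(Y,Y)&=\int D_U^2W_s[V,V]\,dy+\int\pi\big((\diver\zeta)^2-\pa_i\zeta_k\pa_k\zeta_i\big)dx\nonumber\\
&=\int D_U^2W_s[V,V]\,dy-\int\big(2\,\zeta\cdot\na\pi\diver\zeta+\na^2\pi[\zeta,\zeta]\big)dx.
\end{align}
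Thus $\cH_s(Y,Y)\ge c|Y|_{\eta_s}^2-C\norm{Y}^2$. In the stable case, a convex combination with $\cH_s(Y,Y)\ge c\norm{Y}^2$ removes the last term.

For general $\eta$, let $\psi=(\na\eta)^{-1}Y$ and $Y_s=\na\eta_s\,\psi$. By Lemma \ref{A1},
\begin{align*}
\norm{\pa_3(Y-Y_s)}+\norm{a:\na Y-a_s:\na Y_s}=\norm{\pa_3(Y-Y_s)}+\norm{\diver((J-J_s)\psi)}\ls\de|\psi|_*.
\end{align*}
Also $\norm{F}_3\ls\de$. We apply \eqref{HB} at $\eta$ and at $\eta_s$, with the same $\psi$. By \eqref{null1} and \eqref{Bbound},
\begin{align*}
|\cH_\eta(Y,Y)-\cH_s(Y_s,Y_s)|+\big|\norm{Y}^2-\norm{Y_s}^2\big|\ls\de|\psi|_*^2.
\end{align*}
In view of \eqref{equiv}, this proves \eqref{coer} for small $\de$.
\end{proof}

Finally, let $A$ and $M$ be the symmetric $3\times3$ matrices that multiply $\pa_3^2$ in $\diver(\bA\na\,\cdot)$ and in $\diver(\bM\na\,\cdot)$. Both are uniformly positive definite under \eqref{near}. For $A$, this holds because the determinant is affine in rank-one directions, so that $Az\cdot z$ is the value of $D_U^2W$ on the vector $(z,z\cdot ae_3)$. We may therefore solve the definition of $F$ for $\pa_3^2\eta$:
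\begin{align}\label{normal}
\pa_3^2\eta=A^{-1}F+G(y,\na\eta,\pa_h\na\eta),
\end{align}
where $G$ is a smooth function.

\section{Global solution near a stable steady state}\label{s3}

We fix $\de$ as in Proposition \ref{coercive} and Lemma \ref{local}. It does not depend on the integer $N\ge12$ below. The displacement
$$\xi=\eta-\eta_0$$
vanishes on $\pa\Omega$ and at $t=0$. For any quantity $g$ we write $\tilde g=g-g|_{t=0}$.

\subsection{Energy estimates}

Consider a solution of \eqref{Lag} on $[0,T]$ with $v\in L^2_tH^{2,N-1}\cap H^1_tH^{0,N-1}$. We make the a priori assumption that
\begin{align}\label{apriori}
\eqref{near}\text{ holds on }[0,T],\qquad\int_0^T(\ka+\ka^2)\,dt\le1,\qquad\text{where }\ka=\norm{v}_{2,4}+\norm{F}_4.
\end{align}
Constants may depend on $N$ and on an upper bound for $\va_N$, but not on $T$. If $g=g(y,\na\eta)$ is one of the coefficients of Section \ref{s2}, then Lemmas \ref{A1} and \ref{A2} give
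\begin{align}\label{coef}
\norm{g}_{1,4}\ls1,\qquad\norm{\pa_tg}_{1,4}\ls\ka,\qquad\norm{\tilde g}_N\ls\norm{\na\xi}_N,\qquad\norm{\tilde g}_{1,N-1}\ls\norm{\xi}_{2,N-1}.
\end{align}
We shall use the quantities
\begin{align*}
\cE&=\norm{v}_{1,N-1}^2+\norm{\xi}_{2,N-1}^2+\norm{F}_{N-1}^2,&\cV&=\norm{v}_{2,N-1}+\norm{F}_{N-1},\\
\cU_k&=\norm{\pa_3\xi}_k+\norm{\tilde J}_k,&\cL&=\norm{\na v}_{N-1}+\cU_{N-1}+\va_N+\ka\sqrt{\cE}.
\end{align*}
Here $\cV$ and $\cU_N$ will be dissipated, and $\cL$ collects the errors. By Poincar\'e's inequality in $y_3$,
\begin{align}\label{lose}
\norm{\xi}_k+\norm{\na\xi}_{k-1}\ls\cU_k.
\end{align}

We start with the estimate that contains no commutator with the steady state.

\begin{lemma}\label{zero}
If the steady state is stable, there is a functional $E_0$, equivalent to $\norm{\pa_tv}^2+\norm{\na v}^2$, such that
\begin{align}\label{E0}
\frac{d}{dt}E_0+c\big(\norm{\na\pa_tv}^2+\norm{\pa_3v}^2\big)\ls(\ka+\ka^2)E_0.
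\end{align}
\end{lemma}
\begin{proof}
Differentiating \eqref{Lag} in time gives
\begin{align}\label{difft}
m\,\pa_t^2v-\diver(\bM\na\pa_tv)-\diver(\bA\na v)=\diver(\pa_t\bM\,\na v).
\end{align}
We test this with $\pa_tv$ and with $v$. Since $|\pa_t\bA|+|\pa_t\bM|\ls\ka$, we obtain
\begin{align*}
\frac12\frac{d}{dt}\Big(\int m|\pa_tv|^2+\cH_\eta(v,v)\Big)+\cM_\eta(\pa_tv,\pa_tv)&\ls\ka\norm{\na v}\big(\norm{\na v}+\norm{\na\pa_tv}\big),\\
\frac{d}{dt}\Big(\int m\,v\cdot\pa_tv+\frac12\cM_\eta(v,v)\Big)+\cH_\eta(v,v)&\ls\norm{\pa_tv}^2+\ka\norm{\na v}^2.
\end{align*}
Add a small multiple of the second inequality to the first, and use \eqref{coer} with $\Lambda=0$.
\end{proof}

The remaining estimates of this subsection do not require stability. The next one recovers the normal derivatives and the force from the horizontal derivatives of $\na v$.

\begin{lemma}\label{nor}
For $k=0$ and $k=N-1$ there are functionals $\cN_k$, equivalent to $\norm{\pa_3v}_k^2+\norm{F}_k^2$, such that
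\begin{align}
\frac{d}{dt}\cN_0+c\big(\norm{v}_{2,0}^2+\norm{F}^2\big)&\ls\norm{\na v}_1^2+\ka\,\cN_0,\label{N0}\\
\frac{d}{dt}\cN_{N-1}+c\,\cV^2&\ls\norm{\na v}_N^2+(\ka+\ka^2)\cE.\label{NN}
\end{align}
In addition,
\begin{align}\label{recover}
\norm{\pa_tv}_{N-1}\ls\cV+\ka\sqrt{\cE},\qquad\norm{\xi}_{2,N-1}\ls\norm{F}_{N-1}+\norm{\na\xi}_N+\va_N.
\end{align}
\end{lemma}
\begin{proof}
Since $\pa_tF=\diver(\bA\na v)$, the pair $(F,v)$ solves
\begin{align}\label{Fv}
\pa_tF=A\,\pa_3^2v+r_1,\qquad m\,\pa_tv=M\pa_3^2v+F+r_2,
\end{align}
where $r_1,r_2$ are sums of terms $g\,\pa_h\na v$ and $\na g\,\na v$, with $g$ as in \eqref{coef}. We apply \eqref{product} for each $y_3$. In the second kind of term, when the derivatives fall on $\na v$, we put $\na g$ in $L^2_3L^\infty_h$ and use \eqref{trace} for $\na v$. For every $\theta>0$ this gives
\begin{align}\label{r}
\norm{(r_1,r_2)}_k\le\theta\norm{\pa_3^2v}_k+C_\theta\norm{\na v}_{k+1}+C\ka\sqrt{\cE},
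\end{align}
and the last term is absent when $k=0$.

For $|\gamma|\le k$, the derivatives $F^\gamma=\pa^\gamma F$ and $v^\gamma=\pa^\gamma v$ satisfy
\begin{align}\label{Fvg}
\pa_tF^\gamma=A\,\pa_3^2v^\gamma+R_1,\qquad\pa_tv^\gamma=m^{-1}(M\pa_3^2v^\gamma+F^\gamma)+R_2.
\end{align}
If $k=0$, then $R_1,R_2$ obey \eqref{r}. If $k=N-1$, then \eqref{commutator}, \eqref{trace} and \eqref{coef} give
\begin{align}\label{R}
\norm{(R_1,R_2)}\ls\norm{(r_1,r_2)}_k+\norm{(\pa_3^2v,F)}_{k-1}+\ka\sqrt{\cE}.
\end{align}
We multiply the two equations in \eqref{Fvg} by $m^{-1}A^{-1}F^\gamma$ and $-\pa_3^2v^\gamma$. The mixed terms cancel, and so
\begin{align*}
&\frac12\frac{d}{dt}\int\big(m^{-1}A^{-1}F^\gamma\cdot F^\gamma+|\pa_3v^\gamma|^2\big)+c\norm{\pa_3^2v^\gamma}^2\\
&\qquad\ls\norm{R_1}\norm{F^\gamma}+\norm{R_2}^2+\ka\norm{F^\gamma}^2.
\end{align*}
Using $\norm{v^\gamma}\ls\norm{\pa_3^2v^\gamma}$, we also get from \eqref{Fvg} that
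\begin{align*}
-\frac{d}{dt}\int v^\gamma\cdot F^\gamma+c\norm{F^\gamma}^2\ls\norm{\pa_3^2v^\gamma}^2+\norm{(R_1,R_2)}^2.
\end{align*}
We add a small multiple of this inequality to the previous one, sum over $\gamma$, and then take $\theta$ small. For $k=0$ the result is \eqref{N0}. For $k=N-1$ we apply \eqref{interp} to the middle term of \eqref{R} and add a large multiple of \eqref{N0}. This proves \eqref{NN}.

The first bound in \eqref{recover} follows from \eqref{r}--\eqref{R}. For the second, note that $F$ is affine in $\na^2\eta$, so Lemma \ref{A2} gives $\norm{\tilde F-A\pa_3^2\xi}_{N-1}\ls\norm{\na\xi}_N$. Also $\norm{F(0)}_{C^N}\ls\va_N$. Multiplying by $A^{-1}$ and using \eqref{product}, we get
\begin{align*}
\norm{\pa_3^2\xi}_{N-1}\ls\norm{F}_{N-1}+\norm{\na\xi}_N+\va_N+\norm{\pa_3^2\xi}_{L^2_3L^\infty_h}\sup_{y_3}\norm{\na\xi}_{H^{N-1}(\T^2)}.
\end{align*}
By \eqref{trace} the last term is at most $C\norm{\na\xi}_{N-1}^{1/2}\norm{\xi}_{2,N-1}^{1/2}$, and Young's inequality finishes the proof.
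\end{proof}

We come to the main point. For $|\beta|=N$ we define the corrected derivative
\begin{align}\label{Z}
Z=Z^\beta=Y+\sum_{l=1,2}\beta_lK_lY_l,\qquad Y=\pa^\beta\xi,\quad Y_l=\pa^{\beta-e_l}\xi,\quad K_l=a^{-T}\pa_l(a^T).
\end{align}
It consists of the first two terms in the Leibniz expansion of $a^{-T}\pa^\beta(a^T\xi)$, and it vanishes on $\pa\Omega$. Since $\norm{K_l}_{1,2}\ls1$ and $\norm{\pa_tK_l}_{1,2}\ls\ka$, we infer from \eqref{mult} and \eqref{lose} that
\begin{align}\label{ZY}
\norm{\pa_3(Z-Y)}\ls\cU_{N-1},\qquad\norm{\na(Z-Y)}\ls\cU_N,\qquad\norm{\pa_tZ-\pa^\beta v}_{H^1}+\norm{\pa_tZ}\ls\cL.
\end{align}

\begin{lemma}\label{key}
We have
\begin{align}\label{key1}
\norm{\pa^\beta\tilde U-(\pa_3Z,a:\na Z)}\ls\cU_{N-1},
\end{align}
and, for all $\varphi\in H^1_0$,
\begin{align}\label{key2}
\big|\langle\pa^\beta F,\varphi\rangle+\cH_\eta(Z,\varphi)\big|\ls\cL\,|\varphi|_\eta+\norm{F}_{N-1}\norm{\varphi}.
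\end{align}
\end{lemma}
\begin{proof}
The derivative of the determinant is $a$. Hence \eqref{exp2} gives, in $L^2$,
\begin{align*}
\pa^\beta\tilde J=a:\na Y+\sum_l\beta_l\,\pa_la:\na Y_l+O(\norm{\na\xi}_{N-2}).
\end{align*}
By Piola's identity for $a$ and for $\pa_la$, the explicit terms add up to $\diver(a^TZ)=a:\na Z$. Together with \eqref{lose} and \eqref{ZY}, this proves \eqref{key1}.

Let $\psi=(\na\eta)^{-1}\varphi$ and $V=\pa^\beta\tilde U$. We subtract from \eqref{pull} its value at $t=0$, which is $O(\va_N)$ in $C^N$, and apply $\pa^\beta$. The quantities $JW_J-W$ and $W_y$ are functions of $(y,U)$. By \eqref{exp1}, they contribute $D_U(JW_J-W)[V]$ and $D_UW_y[V]$, with errors $O(\cU_{N-1})$ in $L^2$. To the quantity $g=(\na\eta)^TW_p$ we apply \eqref{exp2}, with $z=(\na\xi,\tilde U)$ regarded as independent variables. We get
\begin{align*}
\pa^\beta\tilde g=(\na Y)^TW_p+(\na\eta)^TD_UW_p[V]+\sum_l\beta_l(\na Y_l)^T\pa_l(W_p)+O\big(\cU_{N-1}+\norm{\na\xi}_{N-2}\big).
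\end{align*}
In $L^2$ the sum over $l$ can be as large as $\cU_N$. However, it is tested against $\pa_3\psi$, and \eqref{null2} yields
\begin{align*}
\Big|\int\pa_l(W_p)\cdot(\na Y_l\,\pa_3\psi)\Big|\ls\norm{W_p}_{1,4}\norm{\pa_3Y_l}\,|\psi|_*\ls\cU_{N-1}|\psi|_*.
\end{align*}
Consequently,
\begin{align}\label{k1}
-\big\langle\pa^\beta((\na\eta)^TF),\psi\big\rangle=\cB_\eta(Y,V;\psi)+O\big((\cU_{N-1}+\va_N)|\psi|_*\big).
\end{align}
By \eqref{Bbound}, \eqref{ZY} and \eqref{key1}, we may replace $(Y,V)$ by $(Z,(\pa_3Z,a:\na Z))$ with an error of the same size. We then use \eqref{HB}. By \eqref{null1}, its last term is bounded by $C\norm{F}_3\norm{\pa_3Z}|\psi|_*\ls\ka\sqrt{\cE}|\psi|_*$. Thus
\begin{align}\label{k2}
\cB_\eta(Y,V;\psi)=\cH_\eta(Z,\varphi)+O(\cL|\psi|_*).
\end{align}

It remains to undo the pull-back. For each $y_3$, by \eqref{commutator},
\begin{align*}
\norm{[\pa^\beta,(\na\eta)^T]F}_{L^2(\T^2)}\ls\norm{F}_{H^{N-1}(\T^2)}+\norm{F}_{L^\infty(\T^2)}\norm{\na\xi}_{H^N(\T^2)}.
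\end{align*}
So the pairing of this commutator with $\psi$ is at most $C\norm{F}_{N-1}\norm{\psi}+C\ka\sqrt{\cE}\norm{\psi}_{L^\infty_3L^2_h}$. Now \eqref{key2} follows from \eqref{k1}, \eqref{k2} and \eqref{equiv}.
\end{proof}

With this lemma, the horizontal derivatives can be estimated as in Lemma \ref{zero}.

\begin{lemma}\label{tan}
The functionals
\begin{align*}
E^a&=\frac12\sum_{|\beta|=N}\Big(\int m|\pa^\beta v|^2+\cH_\eta(Z^\beta,Z^\beta)+\Lambda\norm{Z^\beta}^2\Big),\\
E^b&=\sum_{|\beta|=N}\Big(\int\pa^\beta(mv)\cdot Z^\beta+\frac12\cM_\eta(\pa^\beta\xi,\pa^\beta\xi)\Big)
\end{align*}
satisfy
\begin{align}
\frac{d}{dt}E^a+c\norm{\na v}_N^2&\ls(\cV+\cU_N+\cL)\cL+\ka\cE,\label{Ea}\\
\frac{d}{dt}E^b+c\,\cU_N^2&\ls\cV^2+\cL^2+\Lambda\norm{\xi}_N^2+\ka\cE.\label{Eb}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{Lag} and \eqref{key2}, for $\varphi\in H^1_0$,
\begin{align}\label{weak}
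\langle\pa^\beta(m\pa_tv),\varphi\rangle+\int\pa^\beta(\bM\na v):\na\varphi+\cH_\eta(Z,\varphi)=O\big(\cL|\varphi|_\eta+\cV\norm{\varphi}\big).
\end{align}
We split the viscous stress as
\begin{align*}
\pa^\beta(\bM\na v)=\bM\na\pa^\beta v+(\pa^\beta\tilde\bM)\na v+\Gamma.
\end{align*}
Here $\Gamma$ consists of $[\pa^\beta,\bM|_{t=0}]\na v$ and of products in which both $\tilde\bM$ and $\na v$ are differentiated. Applying \eqref{GN} to $\pa_h\tilde\bM$ and $\pa_h\na v$, we find
\begin{align}\label{Gamma}
\norm{(\pa^\beta\tilde\bM)\na v}\ls\ka\sqrt{\cE},\qquad\norm{\Gamma}\ls\cL,\qquad\norm{\Gamma}_1\ls\cV+\cL.
\end{align}

First take $\varphi=\pa_tZ$. By \eqref{recover} and \eqref{ZY}, the inertial term is
\begin{align*}
&\frac12\frac{d}{dt}\int m|\pa^\beta v|^2+O\Big(\norm{\pa_tv}_{N-1}\big(\norm{v}_N+\norm{\pa_tZ-\pa^\beta v}_{H^1}\big)\Big)\\
&\qquad=\frac12\frac{d}{dt}\int m|\pa^\beta v|^2+O\big((\cV+\cL)\cL\big).
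\end{align*}
By \eqref{ZY} and \eqref{Gamma}, the viscous term is $\cM_\eta(\pa^\beta v,\pa^\beta v)+O((\cV+\cL)\cL)$, and the right-hand side of \eqref{weak} is $O((\cV+\cL)\cL)$. Finally,
\begin{align*}
\cH_\eta(Z,\pa_tZ)=\frac12\frac{d}{dt}\cH_\eta(Z,Z)+O(\ka\cE),\qquad\Big|\frac{d}{dt}\norm{Z}^2\Big|\ls\cU_N\cL.
\end{align*}
Summing over $\beta$ gives \eqref{Ea}.

Next take $\varphi=Z$. The inertial term is $\frac{d}{dt}\int\pa^\beta(mv)\cdot Z+O(\cL^2)$. Since $\pa_tY=\pa^\beta v$, the viscous term is
\begin{align*}
\frac12\frac{d}{dt}\cM_\eta(Y,Y)+O(\ka\cE)+\int\Gamma:\na Y+\int\pa^\beta(\bM\na v):\na(Z-Y).
\end{align*}
In the first integral we move one horizontal derivative from $Y$ to $\Gamma$. By \eqref{lose}, \eqref{ZY} and \eqref{Gamma}, both integrals are then $O((\cV+\cL)\cU_N)$. So is the right-hand side of \eqref{weak}, because $|Z|_\eta\ls\cU_N$ by \eqref{key1}. On the other hand, \eqref{coer} and \eqref{key1} give
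\begin{align*}
\sum_{|\beta|=N}\cH_\eta(Z^\beta,Z^\beta)\ge c\,\cU_N^2-C\,\cU_{N-1}^2-C\Lambda\norm{\xi}_N^2.
\end{align*}
Young's inequality now yields \eqref{Eb}.
\end{proof}

The large errors are now of lower order, and we remove them by interpolation as in \cite{TWW}.

\begin{Proposition}\label{high}
There is a functional $E\ge0$ with $E(0)\ls\va_N^2$ and $\cE\ls E+\norm{\na\xi}^2+\va_N^2$ such that
\begin{align}\label{E}
\frac{d}{dt}E+c\,\cV^2\ls\norm{\na v}^2+\norm{\na\xi}^2+\va_N^2+\Lambda\norm{\xi}_N^2+(\ka+\ka^2)\cE.
\end{align}
\end{Proposition}
\begin{proof}
Let $E=E^a+\epsilon_1\cN_{N-1}+\epsilon_2E^b$ with $0<\epsilon_2\ll\epsilon_1\ll1$. By \eqref{coer}, $E^a$ controls $\norm{\pa^\beta v}^2+\norm{Z^\beta}^2$, so the first term of $E^b$ is $O(E^a+\cN_{N-1})$. Hence
\begin{align*}
\norm{v}_{1,N-1}^2+\norm{F}_{N-1}^2+\sum_{|\beta|=N}\norm{\na\pa^\beta\xi}^2\ls E,
\end{align*}
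and the bound for $\cE$ follows from \eqref{recover}. The bound for $E(0)$ holds because $\xi(0)=0$. From \eqref{NN}, \eqref{Ea}, \eqref{Eb} and Young's inequality we get
\begin{align*}
\frac{d}{dt}E+c\,(\cV^2+\cU_N^2)\ls\cL^2+\Lambda\norm{\xi}_N^2+(\ka+\ka^2)\cE.
\end{align*}
By \eqref{interp},
$$\norm{\na v}_{N-1}+\cU_{N-1}\le\theta(\cV+\cU_N)+C_\theta(\norm{\na v}+\norm{\na\xi}).$$
Taking $\theta$ small proves \eqref{E}.
\end{proof}

\subsection{Time decay}

\begin{Proposition}\label{global}
Suppose that the steady state is stable and that $\va_{12}$ is small enough. Then \eqref{Lag} has a global solution, and
\begin{align}\label{Lbound}
\norm{\eta-\eta_s}_{2,4}+\norm{\eta-\eta_s}_{W^{2,\infty}}+\norm{v}_{H^1\cap L^\infty}\ls\va_{12}.
\end{align}
There is a smooth map $\eta_\infty$ such that, for all $r>0$,
\begin{align}\label{Ldecay}
\norm{\eta(t)-\eta_\infty}_{W^{2,\infty}}+\norm{v(t)}_{H^1\cap L^\infty}\le C_r(1+t)^{-r}.
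\end{align}
It is the only map satisfying \eqref{near} that equals $\eta_0$ on $\pa\Omega$ and has $F=0$.
\end{Proposition}
\begin{proof}
\emph{Step 1: decay under \eqref{apriori}.} Lemma \ref{zero} gives $\norm{\na v}\ls\va_N$, and hence $\norm{\na\xi}\ls\va_Nt$. Since $\Lambda=0$, Proposition \ref{high} and Gronwall's inequality imply
\begin{align}\label{growth}
\cE(t)+\int_0^t\cV^2\,d\tau\ls\va_N^2(1+t)^3.
\end{align}
For $K\ge1$, splitting the horizontal frequencies at $\sqrt K$ gives $\norm{\pa_hv}^2\ls K\norm{v}^2+K^{1-N}\norm{v}_N^2$. Therefore
$$E_0\ls K\big(\norm{\na\pa_tv}^2+\norm{\pa_3v}^2\big)+K^{1-N}\cE,$$
and \eqref{E0} yields, for some $c_1>0$,
\begin{align*}
\frac{d}{dt}E_0+\frac{c_1}{K}E_0\ls(\ka+\ka^2)E_0+K^{-N}\va_N^2(1+t)^3.
\end{align*}
We choose $K=1+c_1t/N$, so that the left-hand side is $K^{-N}\frac{d}{dt}(K^NE_0)$. It follows that $E_0\ls\va_N^2(1+t)^{4-N}$. Interpolating with \eqref{growth}, we get
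\begin{align}\label{d1}
\norm{\na v(t)}_k^2\ls\va_N^2(1+t)^{4-N+k},\qquad0\le k\le N-1.
\end{align}
The dissipation in \eqref{N0} controls $\cN_0$. Thus \eqref{N0} and \eqref{d1} with $k=1$ give $\cN_0\ls\va_N^2(1+t)^{5-N}$, and then the case $k=0$ of
\begin{align}\label{d2}
\int_t^{\min\{t+1,T\}}\big(\norm{v}_{2,k}^2+\norm{F}_k^2\big)\,d\tau\ls\va_N^2(1+t)^{5-N+k},\qquad0\le k\le N-1.
\end{align}
The other cases follow by interpolation with \eqref{growth}.

\emph{Step 2: global existence.} Take $N=12$ and $k=4$ in \eqref{d2}. Summing over unit intervals, we obtain
\begin{align*}
\int_0^T(\ka+\ka^2)\,dt\ls\va_{12},\qquad\norm{\eta-\eta_s}_{2,4}\le\norm{\eta_0-\eta_s}_{2,4}+\int_0^T\ka\,dt\ls\va_{12}.
\end{align*}
For small $\va_{12}$ this improves \eqref{apriori}. By \eqref{growth} and Lemma \ref{local}, the solution is global, and \eqref{apriori} holds for every $T$.

The assumption \eqref{apriori} does not involve $N$. So for each larger $N$, \eqref{growth} and Lemma \ref{local} show that the solution keeps the regularity of order $N$ for all time. Then \eqref{d1} and \eqref{d2} hold for all $N$, with no smallness of $\va_N$. Hence $\eta(t)$ converges to some $\eta_\infty$ in every $H^{2,k}$, faster than any power of $t$, and $F=0$ at $\eta_\infty$. By \eqref{normal},
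$$\pa_3^2\eta_\infty=G(y,\na\eta_\infty,\pa_h\na\eta_\infty).$$
Induction on $j$ gives $\eta_\infty\in H^{j,k}$ for all $j,k$, so $\eta_\infty$ is smooth.

\emph{Step 3: pointwise bounds.} By Lemma \ref{A1}, the estimates \eqref{Lbound} and \eqref{Ldecay} are now proved, except for the $L^\infty$ norm of $\pa_3^2\eta$. By \eqref{normal}, it suffices to estimate $F$ in $L^\infty$. Put $\Xi=F-mAM^{-1}v$. In \eqref{Fv} we have $|r_1|+|r_2|\ls\ka(1+|\na^2\eta|)$, and $|\na^2\eta|\ls1+|\Xi|$ by \eqref{normal}. Eliminating $\pa_3^2v$ from \eqref{Fv}, we find for almost every $y$ that
\begin{align*}
\pa_t\Xi+AM^{-1}\Xi=O\big(\ka(1+|\Xi|)\big).
\end{align*}
So $q=(A^{-1}\Xi\cdot\Xi)^{1/2}$ satisfies $\pa_tq+cq\ls\ka(1+q)$, and
\begin{align*}
\norm{\Xi(t)}_{L^\infty}\ls\va_{12}e^{-ct}+\int_0^te^{-c(t-\tau)}\ka(\tau)\,d\tau.
\end{align*}
By \eqref{d2}, the right-hand side is $O(\va_{12})$ and decays faster than any power of $t$.

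\emph{Step 4: uniqueness of the limit.} Let $\eta_\infty+Y$ be another map with the stated properties. Then $Y\in H^1_0$, and testing the difference of the two forces with $Y$ gives $\int_0^1\cH_{\eta_\infty+\theta Y}(Y,Y)\,d\theta=0$. Proposition \ref{coercive} forces $Y=0$.
\end{proof}

\subsection{Proof of Theorem \ref{stable}}

Take $W$ from \eqref{W} and $v_0=u_0\circ\eta_0$. Then $\va_{12}\ls\va$ by \eqref{labels}, and the steady state is stable by \eqref{HdW}. So Proposition \ref{global} applies.

The map $\eta(t)\circ\eta_0^{-1}$ differs from the identity by a map that vanishes on $\pa\Omega$ and has Lipschitz constant $O(\va)$. It is therefore a bi-Lipschitz map of $\bar\Omega$ onto itself. For the same reason $\chi=\eta_\infty\circ\eta_0^{-1}$ is a smooth diffeomorphism, and the straight segment from the identity to $\chi$ is an isotopy fixing $\pa\Omega$.

Now \eqref{frozen} and $u\circ\eta=v$ define a strong solution of \eqref{MHD}. The same formulas at $\eta_\infty$ define a frozen-in image $(\rho_\infty,B_\infty)$ of $(\rho_0,B_0)$, which solves \eqref{state} by \eqref{force}. The estimates \eqref{bound} and \eqref{decay} follow from \eqref{Lbound}, \eqref{Ldecay} and the smoothness of the two steady states. The characterization of $\eta_\infty$ does not involve $u_0$. Proposition \ref{coercive} and \eqref{HdW}, applied at $\eta_\infty$, show that the new state has $\sigma>0$.

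Finally, let $(\rho_i,u_i,B_i)$, $i=1,2$, be strong solutions with the same data, and let
$$X=\norm{\rho_1-\rho_2}^2+\norm{\sqrt{\rho_1}(u_1-u_2)}^2+\norm{B_1-B_2}^2.$$
The $L^2$ estimate for the difference, in which viscosity absorbs $\na(u_1-u_2)$, gives
$$X'\ls\big(1+\norm{(u_1,u_2)}_{W^{1,\infty}}^2+\norm{\pa_tu_2}_{L^3}^2\big)X$$
on bounded time intervals. Hence $X=0$.\hfill$\Box$

\section{Instability when the energy principle fails}\label{s4}

We construct a growing mode by the variational method of \cite{GT1}, and pass to the nonlinear problem by the bootstrap argument of \cite{GS,GHS}. Throughout this section $W=W_s$ and $m=m_s$.

\subsection{A growing mode}

\begin{lemma}\label{mode}
If $\sigma<0$, there is $\la>0$ such that the form
$$\mathcal Q(Y,\varphi)=\la^2\int m\,Y\cdot\varphi+\la\cM_s(Y,\varphi)+\cH_s(Y,\varphi)$$
is nonnegative on $H^1_0$ and has a smooth field $\phi\neq0$ in its kernel.
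\end{lemma}
\begin{proof}
For $\ell>0$, let $\alpha(\ell)$ be the infimum of $\ell\cM_s(Y,Y)+\cH_s(Y,Y)$ over $Y\in H^1_0$ with $\int m|Y|^2=1$. By \eqref{coer} and Rellich's theorem, it is attained and is bounded below uniformly in $\ell$. The function $\alpha$ is concave, hence continuous. The sum $\ell^2+\alpha(\ell)$ is negative for small $\ell$ because $\sigma<0$, and it is positive for large $\ell$. Let $\la$ be a zero and $\phi$ a minimizer. Then $\phi$ solves a strongly elliptic Dirichlet problem with smooth coefficients, so it is smooth.
\end{proof}

\subsection{Proof of Theorem \ref{unstable}}

Take $\eta_0=\eta_s+\iota\phi$ and $v_0=\iota\la\phi$. Through \eqref{frozen} these give data of the required kind, with $\va_{12}\ls\iota$. Put
$$z=\eta-\eta_s,\qquad X(t)^2=\norm{\na z(t)}^2+\int_0^t\norm{\na v}^2d\tau.$$
Choose $C_1$ so that $X\le C_1\iota e^{\la t}$ when $z$ is replaced by the linear solution $\iota e^{\la t}\phi$. Let $T\le T_\iota$ be the largest time up to which the solution exists and satisfies \eqref{apriori} and $X\le2C_1\iota e^{\la t}$. The constants below do not depend on $\iota$ or on $\vartheta\le1$.

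We use Proposition \ref{high} with $N=12$. By \eqref{interp}, $\norm{\xi}_N^2\le\theta\cE+C_\theta\norm{\na\xi}^2$. For small $\theta$ we obtain, on $[0,T]$,
\begin{align*}
\frac{d}{dt}E+c\,\cV^2\le\la E+C(\ka+\ka^2)E+C\norm{\na v}^2+C(1+\ka+\ka^2)\iota^2e^{2\la t}.
\end{align*}
Gronwall's inequality gives $\cE(t)+\int_0^t\cV^2\ls\iota^2e^{2\la t}$. Since $\ka\ls\cV$, summing over unit intervals yields
\begin{align}\label{improve}
\norm{z(t)}_{2,4}+\norm{\na v(t)}+\int_0^t(\ka+\ka^2)\,d\tau\ls\iota e^{\la t}\le\vartheta.
\end{align}

Let $w=e^{-\la t}z-\iota\phi$. Then $w=\pa_tw=0$ at $t=0$, and for $\varphi\in H^1_0$,
\begin{align*}
\int m(\pa_t^2w+2\la\pa_tw)\cdot\varphi+\cM_s(\pa_tw,\varphi)+\mathcal Q(w,\varphi)=-e^{-\la t}\int\mathcal G:\na\varphi,
\end{align*}
where $\mathcal G=(\bM-\bM_s)\na v+\Sigma-\Sigma_s-\bA_s\na z$. By \eqref{improve},
$$\norm{\mathcal G}\ls\norm{\na z}_{L^\infty}\big(\norm{\na v}+\norm{\na z}\big)\ls\iota^2e^{2\la t}.$$
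We take $\varphi=\pa_tw$ and use $\mathcal Q\ge0$, to get
$$\norm{\pa_tw(t)}^2+\int_0^t\norm{\na\pa_tw}^2d\tau\ls\iota^4e^{2\la t}.$$
Another summation over unit intervals gives $\norm{\na w}\ls\iota^2e^{\la t}$. Since $v=e^{\la t}(\iota\la\phi+\pa_tw+\la w)$, we conclude that
\begin{align*}
X\le C_1\iota e^{\la t}+C\iota^2e^{2\la t},\qquad\norm{v-\iota\la e^{\la t}\phi}\le C\iota^2e^{2\la t}.
\end{align*}
For small $\vartheta$, the first bound and \eqref{improve} improve the conditions that define $T$. By Lemma \ref{local}, $T=T_\iota$. The second bound then gives $\norm{v(T_\iota)}\ge\la\vartheta\norm{\phi}-C\vartheta^2$. This is a positive constant if $\vartheta$ is small, and $\norm{u}_{L^2}$ is comparable to $\norm{v}$.\hfill$\Box$

\section{Force-free fields with prescribed braiding}\label{s5}

Without pressure, the energy \eqref{W} is invariant under sliding along the field lines, and it is no longer strictly convex. We add a term that fixes the parametrization of the lines and exerts no force at a critical point. The system \eqref{Lag} then serves only as a device for producing that critical point.

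\begin{proof}[Proof of Theorem \ref{forcefree}]
Since $B_{s,3}$ and $B_{0,3}$ are positive, we may parametrize the field lines by height, so that $\eta_{s,3}=\eta_{0,3}=y_3$. The formula $B\circ\eta=b\,\pa_3\eta/J$ is unaffected by such a reparametrization, and the bounds \eqref{labels} for $\eta_0$ and $b$ remain valid. We take $m=m_s=1$, $v_0=0$ and
\begin{align*}
W(y,p,J)=\frac{b^2|p|^2}{2J}+\frac{p_3^2}{2},
\end{align*}
and we define $W_s$ in the same way with $b_s$. The Hessian takes the value $b^2J^{-1}|q-\theta p/J|^2+q_3^2$ on $(q,\theta)$. It is positive definite where $p_3\ne0$, in particular on a neighborhood $\mathcal K$ of the graph of $U_s$, and this is the only region in which convexity was used. The force is
\begin{align}\label{Fff}
F=J\,(\curl B\times B)\circ\eta+\pa_3^2\eta_3\,e_3,
\end{align}
which vanishes at the steady state.

Let $Y=\zeta\circ\eta_s\in H^1_0$, and put $\zeta'=\zeta-\zeta_3B_s/B_{s,3}$. Then $\zeta_3'=0$, and $\zeta,\zeta'$ have the same $Q$. Since $\curl B_s$ is parallel to $B_s$, we have $\de W_0(\zeta)=\de W_0(\zeta')$. Hence
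\begin{align*}
\cH_s(Y,Y)=\de W_0(\zeta')+\norm{\pa_3Y_3}^2\ge c\big(\norm{\zeta'}^2+\norm{\zeta_3}^2\big)\ge c\norm{Y}^2.
\end{align*}
Proposition \ref{global} provides a smooth $\eta_\infty$, close to $\eta_s$ in $C^1$ and equal to $\eta_0$ on $\pa\Omega$, at which \eqref{Fff} vanishes. The Lorentz force is orthogonal to $\pa_3\eta_\infty$. Taking the scalar product with this vector gives $\pa_3\eta_{\infty,3}\,\pa_3^2\eta_{\infty,3}=0$, and the first factor is close to $1$. So both terms in \eqref{Fff} vanish. The field defined by $\eta_\infty$ is thus force-free, and it is a frozen-in image of $B_0$ as in the proof of Theorem \ref{stable}.

For the last assertion take $B_s=e_3$. If $\zeta_3=0$, then $\de W_0(\zeta)=\norm{\pa_3\zeta}^2+\norm{\diver\zeta}^2$, so the hypothesis holds. We apply the result to the field $B_0$ defined by $b=1$ and $\eta_0(y)=(y_h+y_3(f(y_h)-y_h),y_3)$.
\end{proof}

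\appendix

\section{Analytic tools}

We first list the elementary properties of the anisotropic spaces.

\begin{lemma}\label{A1}
For $0\le j\le k$ we have $\norm{f}_j\ls\norm{f}^{1-j/k}\norm{f}_k^{j/k}$. In particular, for $k\ge1$ and $\theta>0$,
\begin{align}\label{interp}
\norm{f}_{k-1}\le\theta\norm{f}_k+C_\theta\norm{f}.
\end{align}
Moreover,
\begin{align}\label{trace}
\sup_{y_3}\norm{f}_{H^k(\T^2)}^2\ls\norm{f}_k\big(\norm{f}_k+\norm{\pa_3f}_k\big),
\end{align}
and $H^{1,k}$ is an algebra contained in $L^\infty$ when $k\ge2$. If $Y\in H^1_0$, then
\begin{gather}
\norm{Y}_{L^\infty_3L^2_h}\le\norm{\pa_3Y},\label{poin}\\
\norm{\pa_3(gY)}+\norm{|\na g|Y}\ls\norm{g}_{1,2}\norm{\pa_3Y},\qquad\norm{gY}_{H^1}\ls\norm{g}_{1,2}\norm{Y}_{H^1}.\label{mult}
\end{gather}
\end{lemma}
\begin{proof}
The interpolation inequality is H\"older's inequality for horizontal Fourier series. The bounds \eqref{trace} and \eqref{poin} follow from the fundamental theorem of calculus in $y_3$. The other statements follow from these and from $H^2(\T^2)\subset L^\infty(\T^2)$.
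\end{proof}

The next inequalities are applied on $\T^2$ for each fixed $y_3$.

\begin{lemma}\label{A2}
If $|\gamma_1|+\dots+|\gamma_j|\le k$ and $|\gamma|\le k$, then on $\T^2$,
\begin{align}
\norm{\pa^{\gamma_1}f_1\cdots\pa^{\gamma_j}f_j}_{L^2}&\ls\sum_i\norm{f_i}_{H^k}\prod_{l\ne i}\norm{f_l}_{L^\infty},\label{GN}\\
\norm{fg}_{H^k}&\ls\norm{g}_{L^\infty}\norm{f}_{H^k}+\norm{f}_{L^\infty}\norm{g}_{H^k},\label{product}\\
\norm{[\pa^\gamma,g]f}_{L^2}&\ls\norm{\pa_hg}_{L^\infty}\norm{f}_{H^{k-1}}+\norm{f}_{L^\infty}\norm{g}_{H^k}.\label{commutator}
\end{align}
Let $g(y,z)$ be smooth with $g(y,0)=0$, and let $z$ be bounded in $W^{2,\infty}(\T^2)$. Then $\norm{g(y,z)}_{H^k}\ls\norm{z}_{H^k}$, and for $|\beta|=N\ge4$ we have, in $L^2(\T^2)$,
\begin{align}
\pa^\beta\big(g(y,z)\big)&=g_z\,\pa^\beta z+O(\norm{z}_{H^{N-1}}),\label{exp1}\\
\pa^\beta\big(g(y,z)\big)&=g_z\,\pa^\beta z+\sum_l\beta_l\,\pa_l\big(g_z(y,z)\big)\pa^{\beta-e_l}z+O(\norm{z}_{H^{N-2}}).\label{exp2}
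\end{align}
\end{lemma}
\begin{proof}
All but the last two statements are the classical Gagliardo--Nirenberg--Moser estimates; see \cite[Chapter 13, \S3]{T}. To prove \eqref{exp2}, we expand by the chain rule. The terms that contain a derivative of $z$ of order $N$ or $N-1$ are exactly the displayed ones. The term with no derivative of $z$ is $O(|z|)$. Every other term is a bounded function times $\pa^{\gamma_1}z\cdots\pa^{\gamma_j}z$, with $|\gamma_i|\le N-2$ and $\sum|\gamma_i|\le N$. This implies $\sum(|\gamma_i|-2)_+\le N-4$. Factors of order at most two are bounded, and \eqref{GN} applied to $\pa_h^2z$ controls the others. If there are no others, we put one factor in $L^2$. This proves \eqref{exp2}, and \eqref{exp1} follows from it.
\end{proof}

We end with the local theory for \eqref{Lag}.

\begin{lemma}\label{local}
Let $\de$ be small enough, independently of $k\ge4$. Suppose that at a time $t_0$ the map $\eta\in\eta_s+H^{2,k}$ satisfies \eqref{near}, and that $v\in H^{1,k}\cap H^1_0$. Then \eqref{Lag} has a unique solution with
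$$v\in L^2_tH^{2,k}\cap H^1_tH^{0,k}\cap C_tH^{1,k}$$
on $[t_0,t_0+T]$. For fixed $W$ and $m$, the time $T>0$ depends only on a bound for $\norm{\eta-\eta_s}_{2,k}+\norm{v}_{1,k}$ at $t_0$. If also $v(t_0)\in H^2$, then $\pa_tv\in C_tL^2\cap L^2_tH^1_0$ as long as the solution exists, and \eqref{difft} holds in $L^2_tH^{-1}$.
\end{lemma}
\begin{proof}
Let $w$ lie in the ball of radius $R$ of $L^2_tH^{2,k}$, and put $\eta=\eta(t_0)+\int_{t_0}^tw$. For small $T$, this map stays within $2\de$ of $\eta_s$ in $H^{2,4}$ and within distance $1$ of $\eta(t_0)$ in $H^{2,k}$. Consider the linear Dirichlet problem
$$m\,\pa_tv-\diver(\bM(\na\eta)\na v)=f.$$
The operator $m_s\pa_t-\diver(\bM_s\na\,\cdot)$ has maximal $L^2$ regularity, since its spatial part is self-adjoint with domain $H^2\cap H^1_0$. The principal coefficients of our operator differ from its coefficients by $O(\de)$ in $L^\infty$. Moreover, for $|\gamma|=j\le k$, Sobolev's inequality on $\T^2$ and \eqref{trace} give
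\begin{align*}
\norm{\na\bM\,\na v}_j\ls\norm{v}_{1,j}^{1/2}\norm{v}_{2,j}^{1/2},\qquad
\norm{[\pa^\gamma,\bM]\na^2v}+\norm{[\pa^\gamma,m]\pa_tv}\ls\norm{v}_{2,j-1}+\norm{\pa_tv}_{j-1}.
\end{align*}
So the problem is solvable for $j=0$ by perturbation. Horizontal difference quotients and induction on $j$ then yield
\begin{align*}
\norm{v}_{L^2_tH^{2,k}\cap H^1_tH^{0,k}\cap C_tH^{1,k}}\le C\big(\norm{v(t_0)}_{1,k}+\norm{f}_{L^2_tH^{0,k}}\big),
\end{align*}
with $C$ independent of $R$ and of $T\le1$.

Take $f=F(\eta)$. Since $H^{1,k}$ is an algebra, $\bM\in H^{1,k}$ and $F\in H^{0,k}$ are Lipschitz functions of $\eta\in H^{2,k}$ on the set under consideration. Also $\norm{\eta_1-\eta_2}_{C_tH^{2,k}}\le\sqrt T\norm{w_1-w_2}_{L^2_tH^{2,k}}$. Thus $w\mapsto v$ is a contraction of the ball if $R$ is large and $T$ is small.

Finally, $\pa_t\bM\,\na v+\bA\na v\in L^2_tL^2$, because $\na v\in L^2_tL^\infty\cap L^\infty_tL^2$. If $v(t_0)\in H^2$, the equation gives $\pa_tv(t_0)\in L^2$. The last assertion then follows from the energy estimate for difference quotients in time.
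\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} H. Abidi and P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{A} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989).

\bibitem{BFKK} I. B. Bernstein, E. A. Frieman, M. D. Kruskal and R. M. Kulsrud, An energy principle for hydromagnetic stability problems, \emph{Proc. Roy. Soc. London Ser. A} 244 (1958).

\bibitem{B} M. Bineau, On the existence of force-free magnetic fields, \emph{Comm. Pure Appl. Math.} 25 (1972).

\bibitem{CS} I. J. D. Craig and A. D. Sneyd, The Parker problem and the theory of coronal heating, \emph{Solar Phys.} 232 (2005).

\bibitem{EM} D. G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, \emph{Ann. of Math.} 92 (1970).

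\bibitem{EP} A. Enciso and D. Peralta-Salas, Obstructions to topological relaxation for generic magnetic fields, \emph{Arch. Ration. Mech. Anal.} 249 (2025).

\bibitem{GHS} Y. Guo, C. Hallstrom and D. Spirn, Dynamics near unstable, interfacial fluids, \emph{Comm. Math. Phys.} 270 (2007).

\bibitem{GS}Y. Guo and W. Strauss, Instability of periodic BGK equilibria, \emph{Comm. Pure Appl. Math.} 48 (1995).

\bibitem{GT1} Y. Guo and I. Tice, Linear Rayleigh--Taylor instability for viscous, compressible fluids, \emph{SIAM J. Math. Anal.} 42 (2010).

\bibitem{GT2} Y. Guo and I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, \emph{Arch. Ration. Mech. Anal.} 207 (2013).

\bibitem{JJ} F. Jiang and S. Jiang, On the dynamical stability and instability of Parker problem, \emph{Phys. D} 391 (2019). (The title refers to magnetic buoyancy, not to the problem of \cite{P}.)

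\bibitem{LXZ} F. Lin, L. Xu and P. Zhang, Global small solutions of 2-D incompressible MHD system, \emph{J. Differential Equations} 259 (2015).

\bibitem{M} H. K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1, \emph{J. Fluid Mech.} 159 (1985).

\bibitem{N} W. A. Newcomb, Lagrangian and Hamiltonian methods in magnetohydrodynamics, \emph{Nucl. Fusion Suppl.} 2 (1962).

\bibitem{P} E. N. Parker, Topological dissipation and the small-scale fields in turbulent gases, \emph{Astrophys. J.} 174 (1972).

\bibitem{PH} D. I. Pontin and G. Hornig, The Parker problem: existence of smooth force-free fields and coronal heating, \emph{Living Rev. Sol. Phys.} 17 (2020).

\bibitem{TW} Z. Tan and Y. J. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, \emph{SIAM J. Math. Anal.} 50 (2018).

\bibitem{TWW} Z. Tan, Y. J. Wang and Y. Wang, Stability of steady states of the Navier--Stokes--Poisson equations with non-flat doping profile, \emph{SIAM J. Math. Anal.} 47 (2015).

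\bibitem{T} M. E. Taylor, \emph{Partial Differential Equations III: Nonlinear Equations}, Springer, New York, 1996.

\bibitem{vB} A. A. van Ballegooijen, Electric currents in the solar corona and the existence of magnetostatic equilibrium, \emph{Astrophys. J.} 298 (1985).

\bibitem{W} Y. J. Wang, Sharp nonlinear stability criterion of viscous non-resistive MHD internal waves in 3D, \emph{Arch. Ration. Mech. Anal.} 231 (2019).

\bibitem{WW} J. Wu and Y. Wu, Global small solutions to the compressible 2D magnetohydrodynamic system without magnetic diffusion, \emph{Adv. Math.} 310 (2017).

\bibitem{ZL} E. G. Zweibel and H.-S. Li, The formation of current sheets in the solar atmosphere, \emph{Astrophys. J.} 312 (1987).

\end{thebibliography}

\end{document}
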